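\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loss}{loss}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\N}{\mathbf N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fw}{\mathfrak w}
\newcommand{\bc}{\mathbf c}
\newcommand{\bq}{\mathbf q}
\newcommand{\rhobar}{\overline{\rho}}

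\begin{document}

\title[Almost all binary cubics]{The generalized superelliptic equation for almost all binary cubics over a number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known finiteness theorems for the equation $F(x,y)=z^l$, with $F$ an irreducible binary cubic and $l$ variable, assume that $F$ represents no number composed only of primes dividing $2\Delta_F$. Bennett and Dahmen predicted on heuristic grounds that almost all cubics have this property. We prove their prediction, over every number field. We deduce, without assuming any conjecture, that over $\Q$ or any other totally real field a density one set of binary cubics take perfect power values of exponent $l\geq 4$ at only finitely many coprime points.
\end{abstract}

\maketitle

\section{Introduction}

Let $F\in\Z[x,y]$ be an irreducible binary cubic form of discriminant $\Delta_F$. By a theorem of Darmon and Granville \cite{DG}, for each $l\geq4$ the generalized superelliptic equation $F(x,y)=z^l$ has finitely many solutions with $x,y$ coprime. Bennett and Dahmen \cite{BD} gave the first irreducible cubics for which finiteness is known when $l$ is also a variable. Their argument uses modularity and level lowering. It applies when $F$ represents no integer composed only of primes dividing $2\Delta_F$. They checked this condition for explicit infinite families, and argued heuristically in \cite[Section 12]{BD} that it holds for almost all cubics.

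\c Turca\c s \cite{Tu} carried the criterion over to number fields. Over a totally real Galois field he assumes the Eichler--Shimura conjecture, and over a general field he assumes a version of Serre's modularity conjecture as well. In both papers it remains open how often the hypothesis on $F$ is satisfied.

Even the Thue equation $F(x,y)=m$, with $m$ fixed, is poorly understood from this point of view. Akhtari and Bhargava \cite{AB} proved that it fails the integral Hasse principle for a positive proportion of forms, and recorded the conjecture that it is insoluble for almost all. Faye \cite{Fa} recently showed that almost no form has a solution that is small in terms of its coefficients, and explained why the large solutions are the obstacle. The same obstacle appears when one counts elliptic curves by discriminant; see Chan and Koymans \cite{CK}.

The purpose of this paper is to prove the prediction of Bennett and Dahmen over an arbitrary number field $K$. Let $V$ be the $\cO_K$-module of forms
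\[
F(x,y)=\alpha_0x^3+\alpha_1x^2y+\alpha_2xy^2+\alpha_3y^3,\qquad \alpha_j\in\cO_K .
\]
The \emph{size} $\|F\|$ is the largest absolute value of a conjugate of a coefficient, and $V(H)$ is the set of forms of size at most $H$. A property holds for \emph{almost all} $F$ if the proportion of $V(H)$ that has it tends to $1$ as $H\to\infty$. Fix a finite set $S$ of places of $K$ containing the infinite ones, and put
\[
S_F:=S\cup\{\text{prime ideals dividing }2\Delta_F\}.
\]
In \cite{Tu}, the finite primes of $S$ are representatives of the ideal classes.

\begin{thm}\label{thmTM}
Let $K$ be any number field. For almost all binary cubics $F\in\cO_K[x,y]$, the Thue--Mahler equation
\begin{equation}\label{TM}
F(x,y)\in\cO_{K,S_F}^*
\end{equation}
has no solutions in $x,y\in\cO_K$.
\end{thm}

It follows that almost all cubics satisfy the hypotheses on $F$ in both main theorems of \cite{Tu}. Over totally real fields we can also remove the conjecture assumed there, and the requirement that $K$ be Galois.

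\begin{thm}\label{thmreal}
Let $K$ be a totally real number field. For almost all binary cubics $F\in\cO_K[x,y]$ there is a constant $A_F$ such that, for all primes $l>A_F$, the equation
\begin{equation}\label{super}
F(x,y)=z^l
\end{equation}
has no solutions $x,y,z\in\cO_K$ with $\gcd(x,y,z)$ supported on $S_F$.
\end{thm}

\begin{cor}\label{cor}
Let $K$ be totally real. For almost all $F$, only finitely many pairs $((x:y),l)$ with $l\geq4$ arise from solutions of \eqref{super} with $x\cO_K+y\cO_K=\cO_K$. In particular, for almost all binary cubics over $\Z$, equation \eqref{super} has finitely many solutions in integers $x,y,z,l$ with $\gcd(x,y)=1$ and $l\geq4$.
\end{cor}

\noindent\textbf{Remark.} For $K=\Q$ these results also hold for $\GL_2(\Z)$-classes of irreducible cubics ordered by $|\Delta_F|$. Indeed, Davenport \cite{Da} showed that the number of classes with $|\Delta_F|\le X$ is asymptotic to the volume of a fundamental domain, a constant times $X$. Hence all but a proportion $\varepsilon$ of them have a representative of size $O_\varepsilon(X^{1/4})$.

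\subsection{Differences between fixed and moving sets of primes}
A solution of \eqref{TM} approximates the roots of $F$ with total exponent $3$, spread over the places in $S_F$. Roth's method cannot rule out a single such approximation. We compare instead the solutions belonging to many members of a pencil $F+sG$, where $G$ and $s$ are much smaller than $F$. The set $S_{F+sG}$ moves with $s$, and this shapes the proof.
\begin{enumerate}
\item An interpolation determinant, as in \cite{BP,La}, gives a contradiction if it captures more than $2/3$ of the approximation. It captures everything at the places common to the whole pencil. However, we can keep a divisor of $\Delta_F$ fixed along a pencil only if its norm is a little below the square root of the norm of $\Delta_F$.
\item At the remaining primes we capture a part of the approximation, by adding rows to the determinant at the branch points of the pencil. A combinatorial lemma shows that the two contributions together exceed $2/3$, for a good choice of the fixed divisor.
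\item For very large solutions the determinant is non-zero by a Wronskian argument in the style of Shidlovskii \cite{Sh}. For solutions of polynomial size it can vanish. There we use finite differences, following D\"orge \cite{Do}, to build a solution for the generic cubic form, which is impossible.
\end{enumerate}

\section{Typical binary cubics}

Write $g=[K:\Q]$, so that $\#V(H)\asymp H^{4g}$. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends the usual one on $\Q_v$, and $n_v=[K_v:\Q_v]/g$. For a vector or polynomial, $\|\cdot\|_v$ is the maximum norm of the coefficients, $\|\cdot\|=\max_{v\mid\infty}\|\cdot\|_v$ is the size, and $h=\sum_vn_v\log\|\cdot\|_v$ is the height. For an ideal we put $|\mathfrak a|=(\N\mathfrak a)^{1/g}$. Throughout, $H$ is large.

We use the divisor bound in the following form. In fields of bounded degree, a non-zero integer of size $H^{O(1)}$ has $H^{o(1)}$ ideal divisors and $H^{o(1)}$ divisors of size $H^{O(1)}$, uniformly in the field.

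The quadratic and cubic covariants $C_2,C_3$ of $F$ satisfy
\begin{equation}\label{syz}
4C_2^3-C_3^2=27\Delta_FF^2 .
\end{equation}
They are normalized by
\[
C_2(1,0)=\alpha_1^2-3\alpha_0\alpha_2,\qquad
C_3(1,0)=2\alpha_1^3-9\alpha_0\alpha_1\alpha_2+27\alpha_0^2\alpha_3 .
\]
For $1\le Y\le H$ we have
\begin{equation}\label{sing}
\#\{F\in V(Y):\Delta_F=0\}\le Y^{2g}H^{o(1)}.
\end{equation}
Indeed, if $\Delta_F=0$ then \eqref{syz} gives $\alpha_1^2-u^2=3\alpha_0\alpha_2$ with $u\in\cO_K$. We count these solutions by the divisor bound, and for $\alpha_0\neq0$ each leaves at most two values of $\alpha_3$. For $\alpha_0=0$ we use $\Delta_F=\alpha_1^2(\alpha_2^2-4\alpha_1\alpha_3)$ instead.

Let $\fw$ be a squarefree ideal prime to $6$, and let $r=(r_\fp)_{\fp\mid\fw}$ with $r_\fp\in\PP^1(\cO_K/\fp)$. We denote by $\cL(\fw,r)$ the module of forms that vanish doubly at $r_\fp$ modulo each $\fp\mid\fw$. It has index $(\N\fw)^2$ in $V$. In coordinates over $\cO_\fp$ with $r_\fp=(0:1)$, its members satisfy
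\begin{equation}\label{local}
\alpha_2\equiv\alpha_3\equiv0\pmod\fp,\qquad \Delta_F\equiv-4\alpha_1^3\alpha_3\pmod{\fp^2}.
\end{equation}
We call $\cL(\fw,r)$ \emph{$\eta$-balanced} if it has a $\Z$-basis of forms of size at most $H^{1-\eta}$. It then has $O(H^{4g}/(\N\fw)^2)$ elements in $V(2H)$.

\begin{lem}\label{balanced}
Let $0<\eta\le1/20$. At most $H^{g(4-\eta)+o(1)}$ forms in $V(H)$ lie in some $\cL(\fw,r)$ that has $|\fw|\le H^{2-5\eta}$ and is not $\eta$-balanced.
\end{lem}

\begin{proof}
Let $F$ lie in such a module $\cL$. Let $\bc\in K^4$ be a non-zero linear functional of least size with $\bc(\cL)\subset\cO_K$. By Mahler's transference theorem $\cL$ has a $\Z$-basis of size $O(1/\|\bc\|)$, so $\|\bc\|\ll H^{\eta-1}$.

The denominator ideal of $\bc$ divides $\fw$, and we replace $\fw$ by it. This enlarges $\cL$ and keeps $\bc$ minimal. Now $\bc$ determines $r$, because the planes of cubics vanishing doubly at two distinct points are complementary.

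For each $\fw$ fix $m\in\fw$ with all conjugates of absolute value $\asymp|\fw|$. Write $m\bc=(c_0,\dots,c_3)\in\cO_K^4$ and
\[
F^*=c_0x^3+3c_1x^2y+3c_2xy^2+c_3y^3 .
\]
If $r_\fp=(a:b)$, then $(ax+by)^2$ divides $F^*$ modulo $\fp$. Thus $\fw\mid\Delta_{F^*}$. We work in dyadic ranges $|\fw|\asymp W$ and $\|F^*\|\asymp Y$, so that $\|\bc\|\asymp Y/W$ and $Y\ll H^{1-4\eta}$. The pair $(F^*,\fw)$ determines $\cL$, and
\[
\#(\cL\cap V(H))\ll(H+\|\bc\|^{-1})^{4g}W^{-2g}\ll(H^{4\eta}W^2Y^{-4})^g .
\]

There are at most $Y^{4g}H^{o(1)}$ pairs with $\Delta_{F^*}\neq0$. They contribute at most $(H^{4\eta}W^2)^gH^{o(1)}$ forms, which is acceptable.

Suppose that $\Delta_{F^*}=0$ and $\bc(F)\neq0$. Then $Y\gg W/H$. By \eqref{sing} there are at most $(Y^2W)^gH^{o(1)}$ pairs, and they contribute at most $(H^{2+4\eta}W)^gH^{o(1)}$ forms. This is again acceptable.

Finally suppose that $\Delta_{F^*}=0$ and $\bc(F)=0$. Rescale $\bc$ to an integral vector of size $Y'\asymp e^{h(\bc)}\ll Y$. Its kernel in $V$ has covolume $\asymp Y'^g$ and contains $3g$ independent vectors of size $O(Y')$. So it has $O((H^3/Y')^g)$ elements in $V(H)$. By \eqref{sing}, the total is at most $(H^3Y)^gH^{o(1)}$.
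\end{proof}

\begin{prop}\label{typical}
Let $\varepsilon>0$. There are a finite set of places $\Sigma$, containing $S$ and the primes above $6$, and positive constants $c$, $\sigma\le1/8$ and $\eta\le1/20$ with the following property. Let $\cP_F$ be the set of primes outside $\Sigma$ that divide $\Delta_F$. For large $H$, all but a proportion $\varepsilon$ of the forms $F\in V(H)$ satisfy:
\begin{enumerate}
\item[(T1)] $F$ is irreducible, $|\Delta_F|_v\geq cH^4$ for $v\mid\infty$, and $|\Delta_F|_v\geq c$ for finite $v\in\Sigma$.
\item[(T2)] Each $\fp\in\cP_F$ divides $\Delta_F$ exactly once, and $\#\cP_F\le(\log\log H)^2$.
\item[(T3)] $\cP_F$ contains a prime with $H^{4\sigma}\le|\fp|\le H^{1/2}$, and at least $100/\sigma$ primes with $H^{12\eta}\le|\fp|\le H^{\sigma/25}$.
\item[(T4)] Every $\cL(\fw,r)$ that contains $F$ and has $|\fw|\le H^{2-5\eta}$ is $\eta$-balanced.
\end{enumerate}
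\end{prop}

\begin{proof}
We first count the forms with $\fp^2\mid\Delta_F\neq0$ for some $\fp\notin\Sigma$. Suppose that $|\fp|\le H^{7/4}$. By Lemma \ref{balanced} we may assume that $F$ lies in a $\frac1{20}$-balanced $\cL(\fp,r)$. By \eqref{local} it lies in one of two sublattices of index $\N\fp$. Some basis vector has order at least $|\fp|^{1/4}$ modulo such a sublattice. Translating by its multiples, we see that the sublattice has
\[
O\bigl(H^{4g}(\N\fp)^{-2}(|\fp|^{-1/4}+H^{-1/20})\bigr)
\]
elements in $V(H)$. The sum over $r$ and $\fp\notin\Sigma$ is an arbitrarily small proportion of $V(H)$ if $\Sigma$ is large.

If $|\fp|>H^{7/4}$, there are $O(H^{g/2})$ possibilities for the ideal $\Delta_F\fp^{-2}$, and hence for the field $K(\sqrt{-3\Delta_F})$. Fix this field and $\alpha_0,\alpha_1,\alpha_2$. Apart from $O(H^{3g})$ forms, we have $\alpha_0C_2(1,0)\neq0$. By \eqref{syz}, $C_3(1,0)+3\alpha_0\sqrt{-3\Delta_F}$ divides $4C_2(1,0)^3$, and this divisor determines $\alpha_3$. So there are at most $H^{7g/2+o(1)}$ such forms.

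Almost all forms are irreducible. Once $\Sigma$ is fixed, the inequalities in (T1) fail for an arbitrarily small proportion if $c$ is small.

The forms in $V(H)$ are equidistributed, with relative error $O(H^{-1/2})$, modulo any product of two primes of norm at most $H^{1/10}$. The condition $\fp\mid\Delta_F$ has density $1/\N\fp+O(1/(\N\fp)^2)$. Hence $\#\cP_F$ has mean $O(\log\log H)$ on the forms with $\Delta_F\ne0$, which completes (T2). Moreover, for fixed $0<u<u'\le1/10$, the number of prime factors of $\Delta_F$ with norm in $[H^u,H^{u'}]$ has mean and variance $\log(u'/u)+o(1)$. Chebyshev's inequality gives (T3) if we choose first $\sigma$ and then $\eta$ small enough. Lemma \ref{balanced} gives (T4).
\end{proof}

We fix $\varepsilon$ and these constants, and call $F\in V(H)$ \emph{typical} if it satisfies (T1)--(T4). Implied constants may depend on $K$, $S$ and $\varepsilon$ from now on.

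\section{Properties of a putative solution}\label{secsol}

For a typical $F$ and a non-zero $\beta\in K^2$, put
\[
\lambda_v=\max\Bigl(0,\ \log\frac{\|F\|_v\|\beta\|_v^3}{|F(\beta)|_v}\Bigr),\qquad
\Omega=\sum_vn_v\lambda_v .
\]
Since $h(F)=\log H+O(1)$, the product formula gives
\begin{equation}\label{Omega}
\Omega=3h(\beta)+\log H+O(1).
\end{equation}
We call $F$ \emph{exceptional} if it is typical and some $\beta$ has $\lambda_v=0$ for all $v\notin\Sigma\cup\cP_F$. A solution of \eqref{TM} is such a $\beta$. As $\varepsilon$ is arbitrary, Theorem \ref{thmTM} will follow once we show that there are $o(H^{4g})$ exceptional forms. For each of them we fix one $\beta$.

\begin{lem}\label{baker}
We have $\Omega\le H^{O(1)}$.
\end{lem}

\begin{proof}
Let $M$ be the splitting field of $F$, with discriminant $D_M$. Let $S'$ be the set of places of $M$ above $\Sigma\cup\cP_F$. If $u$ is a cross-ratio of $\beta$ and the three roots of $F$, then $u$ and $1-u$ are $S'$-units. The theorem of Bugeaud and Gy\H ory \cite{BG}, with the usual estimate for the $S'$-regulator, gives
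\[
h(u)\le\Bigl((\#S')^{\#S'}\,|D_M|\prod_{\mathfrak P\in S'\text{ finite}}\N\mathfrak P\Bigr)^{C},
\]
where $C$ depends only on $[M:\Q]$. By (T2) this is $H^{O(1)}$. Finally, $h(\beta)\le h(u)+O(\log H)$.
\end{proof}

Fix an integer $d\geq60/\sigma$. To \emph{round} a number will mean to replace it by the largest element not exceeding it of the set
\[
\cR=\{-1,0\}\cup\{\lceil(1+1/d)^k\rceil:k\geq0\}.
\]
This set has $O(\log H)$ elements up to $H^{O(1)}$. For $v\in\Sigma$, let $b_v$ be the rounding of $\lambda_v$.

Let $\fp\in\cP_F$. By \eqref{local} and (T2), $F$ has one double and one simple root modulo $\fp$. Scale $\beta$ to be primitive at $\fp$. If $\beta$ reduces to the double root, then $\ord_\fp F(\beta)=1$ and we put $a_\fp=-1$. Otherwise we let $a_\fp$ be the rounding of $\ord_\fp F(\beta)$.

Write $\mu(\fp)=\log|\fp|$, and extend $\mu$ additively to sets of primes. Then $\mu(\cP_F)=4\log H+O(1)$, and
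\begin{equation}\label{round}
(1-1/d)\Omega-O(1)\le\sum_{v\in\Sigma}n_vb_v+\sum_{\fp\in\cP_F}|a_\fp|\mu(\fp)\le\Omega .
\end{equation}
Let $\nu$ be the least power of $2$ with $\Omega\le\frac14\eta\nu\log H$. Thus $\Omega\asymp\nu\log H$.

Define the \emph{layers} $\cP^t=\{\fp:a_\fp\geq t\}$ for $t\geq1$, and $\cP^{-1}=\{\fp:a_\fp=-1\}$. For $A\subsetneq\cP_F$ put
\[
x_t=\mu(\cP^t\setminus A),\qquad y_t=\mu(\cP_F\setminus A)-x_t,\qquad
\loss(A)=\sum_t\frac{x_ty_t}{x_t+y_t}.
\]
This is the amount of approximation that we shall lose if only the primes of $A$ are kept fixed. The function $xy/(x+y)$ is non-decreasing in both variables, so enlarging $A$ cannot increase the loss.

\begin{lem}\label{losslem}
There is a set $A\subset\cP_F$, containing every $\fp$ with $a_\fp\geq\nu$, such that
\[
\mu(A)\le(2-5\eta)\log H,\qquad
\loss(A)\le\Bigl(\frac13-\frac\sigma{10}\Bigr)\Omega+\frac12\log H .
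\]
\end{lem}

\begin{proof}
Among the small primes in (T3), choose $\fq$ with $|a_\fq|\mu(\fq)\le\sigma\Omega/100$. For the moment we delete $\fq$ from $\cP_F$ and consider only the layers with $t\geq1$. Let $L=\mu(\cP_F\setminus\{\fq\})$, so that $3\log H\le L\le4\log H$, and let $u_t=\mu(\cP^t\setminus\{\fq\})$. Call a layer \emph{thin} if $u_t\le L/2$ and \emph{thick} otherwise. Let $\Omega_1$ and $\Omega_2$ be the sums of $u_t$ over the thin and the thick layers.

Order the primes by decreasing $a_\fp$, and let $\fp_0$ be the first at which the running total of $\mu$ exceeds $L/2$. Let $A_1$ consist of the primes before $\fp_0$, and $A_2$ of those after it. If $\mu(A_1)<\sigma L$, add to $A_1$ the first prime provided by (T3). Then
\[
\sigma L\le\mu(A_1)\le L/2,\qquad\mu(A_2)\le L/2 .
\]
For $A_1$, a thin layer has $x_t=0$, and a thick layer contributes at most
\[
(x_t+y_t)/4\le(1-\sigma)L/4\le(1-\sigma)u_t/2 .
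\]
For $A_2$, a thick layer has $y_t=0$, and a thin layer contributes at most $u_t$. So one of the two sets has loss at most
\[
\min\Bigl(\frac{1-\sigma}2\Omega_2,\ \Omega_1\Bigr)\le\frac{1-\sigma}{3-\sigma}(\Omega_1+\Omega_2)\le\Bigl(\frac13-\frac\sigma5\Bigr)(\Omega_1+\Omega_2).
\]
Let $A$ be that set.

Now restore $\fq$, leaving it outside $A$. The partial derivatives of $xy/(x+y)$ in $x$ and $y$ are at most $1$ and $x/(x+y)$. Hence the loss grows by at most
\[
|a_\fq|\mu(\fq)+2\mu(\fq)\Omega/L\le\sigma\Omega/10 .
\]
If $u=\mu(\cP^{-1})$, the layer $t=-1$ contributes at most
\[
u-\frac{u^2}{\mu(\cP_F)}\le\frac3{10}u+\frac{49}{400}\mu(\cP_F)\le\Bigl(\frac13-\frac\sigma5\Bigr)u+\frac12\log H .
\]
Since $\Omega_1+\Omega_2+u\le\Omega$, the bound for the loss follows.

We have $\mu(A)\le L/2\le(2-6\eta)\log H+O(1)$. Adding the primes with $a_\fp\geq\nu$ increases this by at most $\Omega/\nu\le\frac14\eta\log H$.
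\end{proof}

With this set $A$, put $k_t=\lfloor dx_t/(x_t+y_t)\rfloor$. Then $d\geq k_1\geq k_2\geq\cdots$, and $k_t=0$ for $t\geq\nu$. Define $\psi(-1)=k_{-1}$ and $\psi(a)=k_1+\dots+k_a$ for $a\geq0$. Put
\[
\Phi=\sum_t\frac{k_t(k_t+1)}2\ll\nu,\qquad
\kappa(a)=\frac2d\Bigl(\psi(a)-\frac\Phi{d+1}\Bigr).
\]

\begin{prop}\label{gain}
For every set $\cC$ with $A\subset\cC\subset\cP_F$,
\[
\sum_{v\in\Sigma}n_vb_v+\sum_{\fp\in\cC}|a_\fp|\mu(\fp)+\sum_{\fp\in\cP_F\setminus\cC}\kappa(a_\fp)\mu(\fp)\ \geq\ 2h(\beta)+\frac{\sigma}{20}\Omega .
\]
\end{prop}

\begin{proof}
For $0\le k\le d$ we have $\frac{2k}d-\frac{k(k+1)}{d(d+1)}\le1$. Hence $\kappa(a)\le|a|$, and it is enough to treat $\cC=A$. If $0\le u\le1$ and $k=\lfloor du\rfloor$, then
\[
\frac{2k}du-\frac{k(k+1)}{d(d+1)}\geq u^2-\Bigl(u-\frac kd\Bigr)^2-\frac k{d^2}\geq u^2-\frac{2u}d .
\]
Apply this with $u=x_t/(x_t+y_t)$ and sum over the layers. We obtain
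\[
\sum_{\fp\in\cP_F\setminus A}\kappa(a_\fp)\mu(\fp)\geq\Bigl(1-\frac2d\Bigr)\sum_{\fp\in\cP_F\setminus A}|a_\fp|\mu(\fp)-\loss(A).
\]
By \eqref{round} and Lemma \ref{losslem}, the left side in the proposition is at least
\[
\Bigl(\frac23+\frac\sigma{10}-\frac3d\Bigr)\Omega-\frac12\log H-O(1).
\]
The result follows from \eqref{Omega} and the choice of $d$.
\end{proof}

Let $\fw=\prod_{\fp\in A}\fp$, and let $r$ record the double roots of $F$ modulo these primes. The \emph{label} of $F$ is the tuple
\[
\bigl(\fw,\ r,\ \nu,\ (a_\fp)_{\fp\mid\fw},\ (b_v)_{v\in\Sigma},\ (k_t)_t\bigr).
\]
The sequence $k_1,k_2,\dots$ drops at most $d$ times, and only after indices in $\cR$. So by Lemma \ref{baker} and (T2), each pair $(\fw,r)$ occurs in at most $(\log H)^{O((\log\log H)^2)}=H^{o(1)}$ labels.

\section{An interpolation determinant}\label{secdet}

Fix the label of an exceptional form. By (T4), $\cL=\cL(\fw,r)$ is $\eta$-balanced. The ideal $\fe=\prod_{a_\fp\geq\nu}\fp^{\lfloor a_\fp/\nu\rfloor}$ depends only on the label, and $|\fe|\le H^{\eta/4}$. Take a non-zero element of $\fe$ of size $O(H^{\eta/4})$. Multiply it by a power, of size $\asymp H^{\eta/4}$, of the product of the rational primes below $\Sigma$, and call the result $\varrho$.

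Multiplying four suitable basis vectors of $\cL$ by $\varrho$, we get $K$-linearly independent forms $G_1,\dots,G_4\in\fe\cL$. For a constant $\eta_1>0$ and all typical $F$, they satisfy
\begin{equation}\label{smallG}
\|G_j\|_v\le H^{-\eta_1}\|F\|_v\qquad(v\in\Sigma).
\end{equation}
Let $B$ be a large integer, to be fixed in Proposition \ref{det}, and put
\[
U=\lfloor H^{1/B^2}\rfloor,\qquad D=B\nu,\qquad T=1+\lfloor\nu/B\rfloor .
\]
We assume $U\le H^{\eta_1/4}$. In this section the implied constants do not depend on $B$.

Let $G$ be one of the $G_j$, and let $F_0$ be an exceptional form with the given label. Write $F_s=F_0+sG$ and $\Delta(s)=\Delta_{F_s}$. We consider the integers $i$ with $|i|<U$ for which $F_i$ is exceptional with the given label. We write $\beta_i$, $\cP_i$ and $a_{\fp,i}$ for the data attached to $F_i$.

Let $\cC$ be the set of primes outside $\Sigma$ that divide every coefficient of $\Delta(s)$. It contains the primes of $\fw$ and is contained in each $\cP_i$. By (T1) and (T2), $\|\Delta\|_v\ll|\Delta(i)|_v$ for $v\in\Sigma$, and $\|\Delta\|_\fp=|\Delta(i)|_\fp$ for $\fp\in\cC$. The product formula therefore gives, for every $i$,
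\begin{equation}\label{htau}
\sum_{\Delta(\tau)=0}h(\tau)\le h(\Delta)+O(1)\le\mu(\cP_i\setminus\cC)+O(1).
\end{equation}

Let $v\in\Sigma$. After scaling, $F_0$ lies in a fixed compact set of separable forms over $K_v$. By \eqref{smallG} and the implicit function theorem, $F_s$ has three linear factors that are analytic on $|s|_v\le H^{\eta_1/2}$, have norm $\asymp1$ there, and have uniformly separated roots. For each $i$, one of them, say $L(s)$, satisfies
\begin{equation}\label{near}
|L(i)(\beta_i)|_v\ll e^{-b_v}\|\beta_i\|_v .
\end{equation}

We sort the integers $i$ into \emph{classes}, according to this factor at each $v\in\Sigma$ and the numbers $a_{\fp,i}$ for $\fp\in\cC$. There are $H^{o(1)}$ classes. Fix one, $I$. For $\fp\in\cC$ we drop the index $i$ from $a_{\fp,i}$, and define $b_\fp$ by $n_\fp b_\fp=|a_\fp|\mu(\fp)$.

The next lemma extends each solution to a formal arc over the pencil.

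\begin{lem}\label{arc}
Let $i\in I$, and put $\delta_i=3\Delta(i)$ and $s=i+\delta_i^2\xi$. There is a matrix $\gamma_i\in1+\delta_i\xi M_2(\cO_K[[\xi]])$ with $F_s\circ\gamma_i=F_i$. At each infinite place it converges on a disc $|\xi|\le H^{-C}$, with $C=O(1)$, on which $|s-i|\le1$ and $\|\gamma_i\|_v\le2$.
\end{lem}

\begin{proof}
The derivative $J$ of the map $\gamma\mapsto F_i\circ\gamma$ at the identity is the Sylvester matrix of the two partial derivatives of $F_i$. Its determinant is $\pm\delta_i$. For $\gamma=1+\delta_iY$ we have
\[
F_s\circ\gamma-F_i=\delta_iJY+\delta_i^2\bigl(\xi G+R(\xi,Y)\bigr).
\]
Here $R$ has integral coefficients of size $H^{O(1)}$ and no terms of total degree less than $2$. Our equation becomes $Y=\mp\operatorname{adj}(J)(\xi G+R(\xi,Y))$. Iteration solves it in $\cO_K[[\xi]]$, and is a contraction when $|\xi|$ and $\|Y\|_v$ are bounded by suitable negative powers of $H$.
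\end{proof}

For a polynomial $P(s;x,y)$ we write
\[
P[i]=P(i+\delta_i^2\xi;\ \gamma_i(\xi)\beta_i),
\]
a power series in $\xi$. For a power series $f$ in $\xi$, let $\langle f\rangle_v$ be the supremum of the absolute values of its coefficients if $v$ is finite, and its maximum on $|\xi|\le H^{-C}$ if $v$ is infinite.

The arcs stay close to the roots, for the following reason. If $L(s)$ is a linear factor of $F_s$ with power series coefficients, then $L(s)\circ\gamma_i$ divides $F_i$. So it is a power series multiple of $L(i)$, and
\begin{equation}\label{stay}
\langle L[i]\rangle_v=\frac{\langle L(s)\circ\gamma_i\rangle_v}{\|L(i)\|_v}\,|L(i)(\beta_i)|_v .
\end{equation}

\begin{lem}\label{common}
For each $v\in\Sigma\cup\cC$ there is a non-zero $\ell_v\in\overline K_v[s;x,y]$, linear in $x,y$ and of degree $O(\nu)$ in $s$, such that
\[
\langle\ell_v[i]\rangle_v\ll e^{-b_v}\|\ell_v\|_v\|\beta_i\|_v\qquad\text{for all }i\in I .
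\]
For $v\in\cC$ the implied constant in this inequality is $1$.
\end{lem}

\begin{proof}
For $v\in\Sigma$, truncate the Taylor series at $s=0$ of the factor $L(s)$ in \eqref{near}. Truncation in degree $m$ makes an error $O(((U+1)H^{-\eta_1/2})^m)$ on $|s|_v\le U+1$. Since $b_v\ll\nu\log H$, some $m\ll\nu$ suffices, by \eqref{stay}.

Let $\fp\in\cC$. Choose coordinates over $\cO_\fp$ in which $F_0$ reduces to a non-zero multiple of $x^2y$. The coefficients of $s$ and $s^2$ in $\Delta(s)$ vanish modulo $\fp$. This forces, in turn, the coefficients of $y^3$ and $xy^2$ in $G$ to vanish modulo $\fp$. Thus the coefficients $\alpha_j=\alpha_j(s)$ of $F_s$ satisfy \eqref{local}, and $\alpha_1(i)$ is a unit for $i\in I$.

If $a=a_\fp\le0$ we take $\ell_\fp=x$; note that $\gamma_i\equiv1\pmod\fp$. Suppose that $a\geq1$. Let $\omega\in\Z[[X,Y]]$ be the solution of $\omega^3-\omega^2+X\omega-Y=0$ with $\omega(0,0)=1$. Near each $i$, the factor of $F_s$ belonging to the simple root is
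\[
L=\alpha_0x+\alpha_1\,\omega\bigl(\alpha_0\alpha_2/\alpha_1^2,\ \alpha_0^2\alpha_3/\alpha_1^3\bigr)\,y .
\]
Discard the terms of $\omega$ of total degree at least $a$, and multiply by $\alpha_1^{3a}$. We get a polynomial $\ell_\fp$ of norm $1$ and degree at most $3a+1$ in $s$. It is congruent to $\alpha_1^{3a}L$ modulo $\fp^a$, so the required inequality follows from \eqref{stay}.

If $a<\nu$ we are done. If $a\geq\nu$, then $G\equiv0$ modulo $\fp^{\lfloor a/\nu\rfloor}$. The terms of $\ell_\fp$ of degree at least $2\nu$ in $s$ then vanish modulo $\fp^a$, and we discard them.
\end{proof}

We turn to the primes that move. Let $\cV$ be the space of polynomials $P(s;x,y)$ that are homogeneous of degree $d$ in $x,y$ and of degree less than $D$ in $s$. Its dimension is $N=(d+1)D$.

Let $\tau$ be a simple zero of $\Delta(s)$. Then $F_\tau$ is a smooth point of the discriminant hypersurface, so it has one simple and one double root. Let $u$ be $x/y$ or $y/x$, chosen to be finite at the simple root. Let $u=\vartheta(s)$ be the power series root of $F_s$ through that point. The \emph{branch conditions} at $\tau$ are the following.
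\begin{enumerate}
\item[(a)] If $P=\sum_kc_k(s)(u-\vartheta(s))^k$ after dehomogenizing, then $c_k$ vanishes at $\tau$ to order at least
\[
\phi(k)=\sum_{t\geq1}\max(k_t-k,0).
\]
\item[(b)] As a function of two variables, $P$ has multiplicity at least $k_{-1}$ at the point given by $\tau$ and the double root of $F_\tau$.
\end{enumerate}
Condition (a) says that $P$ lies locally in the ideal generated by the $(s-\tau)^{\phi(k)}F_s^k$. So neither condition depends on the coordinate on $\PP^1$.

Together, (a) and (b) require the vanishing of $\Phi$ Taylor coefficients, each of order $O(\nu)$. We regard these as linear functionals on $\cV$, written in the monomial basis. The numbers $\tau$ and the roots of $F_\tau$ have height $O(\log H)$. By Eisenstein's estimate, which is the iteration of Lemma \ref{arc} applied to a simple root, the first $O(\nu)$ coefficients of $\vartheta$ have joint height $O(\nu\log H)$. Expanding the monomials, we find that each of these functionals has height at most
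\begin{equation}\label{hrow}
D\,h(\tau)+O(D+\nu\log H).
\end{equation}

\begin{lem}\label{moving}
Let $i\in I$, let $\fp\in\cP_i\setminus\cC$, and let $\pi$ be a uniformizer at $\fp$. If $P\in\cV\otimes\overline K_\fp$ satisfies the branch conditions at all simple zeros of $\Delta(s)$, then
\[
\langle P[i]\rangle_\fp\le|\pi|_\fp^{\psi(a_{\fp,i})}\|P\|_\fp\|\beta_i\|_\fp^d .
\]
\end{lem}

\begin{proof}
Scale $P$ and $\beta_i$ to have norm $1$, and put $a=a_{\fp,i}$. We may assume that $a\neq0$. As $\fp\notin\cC$, Weierstrass preparation in $\cO_\fp[[s-i]]$ writes $\Delta(s)$ as a unit times a distinguished polynomial $E(s)$. By (T2), $E$ is an Eisenstein polynomial in $s-i$. Its zeros are therefore simple zeros of $\Delta$. Choose an affine coordinate $u$ over $\cO_\fp$ that is finite at the reduction of $\beta_i$.

Suppose that $a\geq1$. By Hensel's lemma, the simple root of $F_i$ modulo $\fp$ lifts to a root $\vartheta(s)\in\cO_\fp[[s-i]]$ of $F_s$. Write $P=\sum c_k(s)(u-\vartheta(s))^k$, where the $c_k$ are integral power series. By (a), $c_k$ is an integral multiple of $E^{\phi(k)}$. On the arc, $E$ is divisible by $\pi$, and $u-\vartheta(s)$ is divisible by $\pi^a$ because of \eqref{stay}. It remains to observe that
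\[
\phi(k)+ka\geq\sum_{t=1}^a\bigl(\max(k_t-k,0)+k\bigr)\geq\psi(a).
\]

Suppose that $a=-1$. We now take for $\vartheta(s)$ the root of $\partial F_s/\partial u$ that lifts the double root of $F_i$ modulo $\fp$. At each zero $\tau$ of $E$ it equals the double root of $F_\tau$. By (b), $E^{k_{-1}-k}$ divides $c_k$ for $k\le k_{-1}$. Both $E$ and $u-\vartheta(s)$ are divisible by $\pi$ on the arc, and the result follows.
\end{proof}

\begin{prop}\label{det}
If $B$ is a sufficiently large constant, there is a non-zero $P\in\cV$, with coefficients in $K$, such that $P[i]\equiv0\pmod{\xi^T}$ for all $i\in I$.
\end{prop}

\begin{proof}
Suppose not. Then the functionals
\[
P\longmapsto\text{coefficient of $\xi^m$ in $P[i]$}\qquad(i\in I,\ 0\le m<T)
\]
span the dual of $\cV$. Choose a maximal independent set among the functionals defining the branch conditions, and call these the \emph{branch rows}. Their number is $N_0\le4\Phi\ll\nu$. Complete them to a basis of the dual using $N_1=N-N_0$ of the functionals displayed above, the \emph{arc rows}. Let $\Theta\neq0$ be the determinant of these rows in the monomial basis. It lies in the splitting field of $\Delta(s)$.

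Let $w$ be a place of that field, above the place $v$ of $K$. Let $\Pi_w$ be the product of the $w$-norms of the branch rows and of one factor $\|\beta_i\|_v^d$ for each arc row.

Suppose that $v=\fp\notin\Sigma\cup\cC$. Choose a $w$-integral basis of $\cV$ in which $N_1$ vectors satisfy the branch conditions. The matrix becomes block triangular. The arcs are integral, so Lemma \ref{moving} gives
\begin{equation}\label{est1}
|\Theta|_w\le\Pi_w\prod_{\substack{\text{arc rows}\\ \fp\in\cP_i}}|\pi|_\fp^{\psi(a_{\fp,i})}.
\end{equation}

Suppose that $v\in\Sigma\cup\cC$. Over a finite extension of the completion, let $\cV^k\subset\cV$ be the subspace of multiples of $\ell_v^k$. Then $\dim\cV^k\geq(d+1-k)D-O(\nu)$, so
\[
\sum_{k=1}^d\dim\cV^k\geq\frac{dN}2-O(\nu).
\]
Choose an orthonormal basis adapted to this flag. An arc row takes on a basis vector in $\cV^k$ a value of absolute value at most $\Xi_ve^{-kb_v}\|\beta_i\|_v^d$, where
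\[
\Xi_v=1\quad(v\in\cC),\qquad\Xi_v=U^{O(D)}H^{O(T-1)}\quad(v\in\Sigma).
\]
At finite places this follows from Lemma \ref{common} and Gauss's lemma. At infinite places we use Gelfond's inequality for the norm of a factor, and Cauchy's estimate on $|\xi|\le H^{-C}$. In each term of the expansion of the determinant, only $N_0$ columns are paired with branch rows. After absorbing factors such as $N!$ into $\Xi_v^N$ at the infinite places, we get
\begin{equation}\label{est2}
|\Theta|_w\le\Pi_w\,\Xi_v^N\exp\Bigl(-b_v\Bigl(\frac{dN}2-O(\nu)\Bigr)\Bigr).
\end{equation}

Put $\Gamma=\sum_{v\in\Sigma\cup\cC}n_vb_v\ll\nu\log H$. We insert \eqref{est1} and \eqref{est2} into the product formula, and bound the heights of the branch rows by \eqref{hrow} and \eqref{htau}. Since $D=N/(d+1)$, we obtain
\begin{multline*}
0\le\frac{N\Phi}{d+1}\min_{i\in I}\mu(\cP_i\setminus\cC)-\frac{dN}2\Gamma
+\sum_{\text{arc rows}}\Bigl(d\,h(\beta_i)-\sum_{\fp\in\cP_i\setminus\cC}\psi(a_{\fp,i})\mu(\fp)\Bigr)\\
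+O\bigl(\nu^2\log H+ND\log U+N(T-1)\log H\bigr).
\end{multline*}
By the choice of $U$, $D$ and $T$, the error term is $O(\nu^2\log H)$. Within this error we may replace $N$ by $N_1$ in the first two terms and distribute them among the arc rows. This gives
\[
\sum_{\text{arc rows}}\Bigl(\Gamma+\sum_{\fp\in\cP_i\setminus\cC}\kappa(a_{\fp,i})\mu(\fp)-2h(\beta_i)\Bigr)\le O(\nu^2\log H).
\]
By Proposition \ref{gain}, each summand is positive and $\gg\nu\log H$. Hence $N_1\ll\nu$, and so $B\nu\le N\ll\nu$. This is false for large $B$.
\end{proof}

\section{The proof of Theorem \ref{thmTM}}

We fix $B$ as in Proposition \ref{det}, and allow implied constants to depend on it. We keep the notation of Section \ref{secdet}, including the polynomial $P$.

\begin{lem}\label{large}
If $\nu\geq2Bd$, then $\#I=O(1)$.
\end{lem}

\begin{proof}
Differentiating $F_s\circ\gamma_i=F_i$ shows that $\Delta(s)\,d\gamma_i/ds=M(s)\gamma_i$. Here $M\in M_2(K[s])$ has degree at most $3$ and does not depend on $i$. Define
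\[
\partial Q=\Delta(s)\frac{\partial Q}{\partial s}+\Bigl(\frac{\partial Q}{\partial x},\frac{\partial Q}{\partial y}\Bigr)M(s)\binom xy .
\]
This operator preserves the degree in $x,y$, raises the degree in $s$ by at most $3$, and satisfies $(\partial Q)[i]=\Delta(s)\frac d{ds}Q[i]$.

Let $\cN$ be the $K(s)$-span of the $\partial^kP$. It has a basis $P,\dots,\partial^{m-1}P$ with $m\le d+1$. Let $W(s)$ be a non-zero $m\times m$ minor of the matrix of coefficients of this basis. Then $\deg W\ll D$.

Suppose that $P[i]\neq0$. The elements of $\cN$ that are regular at $s=i$ form a $\partial$-stable free module over the local ring at $i$, with basis $Q_1,\dots,Q_m$, say. Since $\partial$ lowers a positive order of vanishing on the arc, some $Q_j[i]$ is a unit. Write $\partial^kP=\sum_jR_{kj}Q_j$ for $0\le k<m$. Then $\sum_jR_{kj}Q_j[i]$ vanishes to order at least $T-d$ for every $k$. By Cramer's rule so does $\det(R_{kj})$, and hence so does $W$ at $s=i$. As $T-d\gg\nu\gg D$, this happens for $O(1)$ values of $i$.

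Now consider the $i$ with $P[i]=0$. The expression
\[
\iota=\frac{C_3(\beta)^2}{\Delta_FF(\beta)^2}
\]
depends only on the $\GL_2$-orbit of the pair consisting of $F$ and the point $\beta\in\PP^1$. So it is constant along each arc. The form $P$ has at most $d$ roots over $\overline{K(s)}$, so at most $d$ values of $\iota$ occur. These values are non-zero. Indeed, in coordinates with $\beta=(1,0)$ and $\alpha_1=0$ we have $C_3(\beta)=27\alpha_0^2\alpha_3$, and $F_i$ is irreducible.

If $i$ and $i'$ give the same value, then $\Delta(i)/\Delta(i')$ is a square in $K$. By (T2) it is a unit outside $\Sigma$. By \eqref{smallG} and (T1) it is $1+o(1)$ at every place of $\Sigma$. The product formula forces it to be $1$.

Finally, $\Delta(s)$ is not constant. This is clear if $G$ is proportional to $F_0$. Otherwise $F_0/G$ is a map of degree $3$, and has at least two branch points. So at most $4d$ values of $i$ have $P[i]=0$.
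\end{proof}

Suppose next that $\nu<2Bd$, so that $\Omega\ll\log H$. For an exceptional form with the given label and with $\beta=(x,y)$, put
\[
\bq(F)=(q_0,q_1,q_2,q_3)=\frac{(\varrho\Delta_F)^n}{F(x,y)}\,(x^3,x^2y,xy^2,y^3).
\]
For a suitable constant $n$, this vector lies in $\cO_K^4$. Indeed, at $\fp\in\cP_F$ the denominator to be cleared has order at most $2|a_\fp|\le2\nu\ord_\fp(\varrho\Delta_F)$. At a finite $v\in\Sigma$ it has order $O(\log H)$, while $\ord_v\varrho\gg\log H$. Clearly $\|\bq(F)\|\le H^{O(1)}$.

\begin{lem}\label{small}
Let $\nu<2Bd$. There are constants $k$ and $0<\theta<1/(4B^2)$ with the following property. After deleting $O(U^{1/2})$ elements of $I$, the elements in any interval of length $H^\theta$ fall into $O(1)$ subsets, on each of which $i\mapsto\bq(F_i)$ agrees with a polynomial map of degree less than $k$.
\end{lem}

\begin{proof}
Here $N=O(1)$ and $h(\beta_i)\ll\log H$. By Proposition \ref{det} and Cramer's rule, there is a non-zero $P\in\cV$, with integral coefficients of size $H^{O(1)}$, such that $P(i;\beta_i)=0$ for $i\in I$. For $0\le j\le3$, let $R_j(s,Z)$ be the resultant of the two binary forms
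\[
P(s;x,y)\qquad\text{and}\qquad ZF_s(x,y)-(\varrho\Delta(s))^nx^{3-j}y^j .
\]
It is non-zero, because $F_s$ is prime to $xy$. It has bounded degree and integral coefficients of size $H^{O(1)}$, and $R_j(i,q_j(F_i))=0$.

For each $j$ and each complex embedding of $K$, mark the zeros of the leading coefficient of $R_j$ in $Z$, and the points where two distinct roots $Z(s)$ meet. Delete the $i$ within distance $U^{1/2}$ of one of these $O(1)$ points. On the disc of radius $U^{1/2}/2$ about a remaining element, the roots $Z(s)$ are holomorphic and bounded by $H^{O(1)}$. In an interval of length $H^\theta$, sort the remaining $i$ according to the roots that give the conjugates of the $q_j(F_i)$.

Take $k+1$ elements of one subset, and form the divided difference of order $k$ of $q_j$. By Cauchy's formula its conjugates are at most $H^{O(1)}(U^{1/2}/4)^{-k}$. We choose $k$ to make this less than $H^{-1}$. The divided difference has a denominator of at most $H^{\theta k(k+1)/2}$. For small $\theta$ it must therefore vanish.
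\end{proof}

By a \emph{cube} we mean a set $\{F+s_1G_1+\dots+s_4G_4:0\le s_j<U\}$, with $F\in\cL$ and $s_j\in\Z$.

\begin{prop}\label{cube}
There is a constant $\delta>0$ such that every cube contains at most $U^4H^{-\delta}$ exceptional forms with the given label.
\end{prop}

\begin{proof}
If $\nu\geq2Bd$, Lemma \ref{large} shows that each line in direction $G_1$ contains $H^{o(1)}$ of these forms, which is enough.

Let $\nu<2Bd$. Fix an integer $m>2k+4n$ and $0<\delta<\theta/m^3$, and suppose that the bound fails. On every line in each of the four directions, and for every class, delete the forms excluded in Lemma \ref{small}. This removes at most $U^{7/2}H^{o(1)}$ forms. Some subcube of side $U'=\lfloor H^\theta\rfloor$ contains $\gg U'^4H^{-\delta}$ of the remaining ones.

For each direction in turn, keep on every line of this subcube only the subset from Lemma \ref{small} that has the most surviving forms. At least $U'^4H^{-\delta-o(1)}$ forms survive all four steps. By a theorem of Erd\H os \cite{Er}, for large $U'$ any set of at least $(4U')^{4-1/m^3}$ points of such a subcube contains a product $I_1\times\dots\times I_4$ with $\#I_j=m$. So the survivors contain such a product.

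On this product, $\bq$ is a polynomial of degree less than $k$ along each line in a coordinate direction. By Lagrange interpolation it agrees with a single polynomial map, of degree less than $k$ in each $s_j$. The identities
\[
q_0q_2=q_1^2,\qquad q_1q_3=q_2^2,\qquad q_0q_3=q_1q_2,\qquad\sum_j\alpha_jq_j=(\varrho\Delta_F)^n
\]
hold on the product and have degree less than $m$ in each variable. So they hold identically. The $G_j$ form a basis of the space of cubics. We have therefore constructed a morphism $F\mapsto\beta(F)$ from the variety of separable cubics over $\overline K$ to $\PP^1$, such that $\beta(F)$ is never a root of $F$.

No such morphism exists. Fix $F$, and identify the complement of its roots with $\PP^1\setminus\{0,1,\infty\}$. The map $\gamma\mapsto\gamma\beta(F\circ\gamma)$ is then a function $u$ on $\GL_2$ such that $u$ and $1-u$ are both units. Every unit on $\GL_2$ is a constant times a power of the determinant, so $u$ is constant. Hence $\beta(F)$ is fixed by the stabilizer of $F$. But this stabilizer acts on $\PP^1$ as the group $S_3$ permuting the roots, which has no common fixed point.
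\end{proof}

We can now finish the proof. An exceptional form with the given label lies in $U^4$ cubes, and their base points lie in $\cL\cap V(2H)$. By Proposition \ref{cube}, the number of such forms is at most
\[
H^{-\delta}\,\#(\cL\cap V(2H))\ll H^{4g-\delta}(\N\fw)^{-2}.
\]
Summing over the labels, we find that the number of exceptional forms is at most
\[
H^{4g-\delta+o(1)}\sum_{\substack{\fw\text{ squarefree}\\|\fw|\le H^2}}\ \prod_{\fp\mid\fw}\frac{\N\fp+1}{(\N\fp)^2}=H^{4g-\delta+o(1)} .
\]
As explained in Section \ref{secsol}, this proves Theorem \ref{thmTM}.\qed

\section{$K$ totally real and the proof of Theorem \ref{thmreal}}

Enlarging $S$ only strengthens Theorem \ref{thmreal}. So we assume that $S$ contains the primes above $6$ and a prime in each ideal class.

The primes that are inert in $K(\sqrt{-1})$ have a divergent sum of reciprocal norms. Hence almost all $F$ have a prime $\fq$ with
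\begin{equation}\label{goodq}
\fq\nmid6,\qquad\fq\parallel\Delta_F,\qquad\N\fq\equiv3\pmod4 .
\end{equation}
Theorem \ref{thmreal} thus follows from Theorem \ref{thmTM} and the next proposition. Its proof follows the method of \cite{BD} and \cite{Tu}. We use $\fq$ to reach a known case of the Eichler--Shimura conjecture, much as Freitas and Siksek \cite{FS} use a prime above $2$.

\begin{prop}
Let $K$ be totally real. Let $F$ be an irreducible binary cubic over $\cO_K$ that has a prime $\fq$ as in \eqref{goodq}, and for which \eqref{TM} is insoluble. Then there are only finitely many primes $l$ for which \eqref{super} has a solution with $\gcd(x,y,z)$ supported on $S_F$.
\end{prop}

\begin{proof}
Suppose that there are infinitely many such $l$. To a solution $\beta=(x,y)$ we attach the curve
\[
E:\ Y^2=X^3-3C_2(\beta)X+C_3(\beta),
\]
a twist of the Frey curve of \cite{BD}. By \eqref{syz},
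\begin{equation}\label{frey}
\Delta_E=2^43^6\Delta_FF(\beta)^2,\qquad c_4=144\,C_2(\beta),\qquad j=\frac{2^8C_2(\beta)^3}{\Delta_FF(\beta)^2}.
\end{equation}
The roots of its defining cubic are the images of the roots of $F$ under an element of $\operatorname{PGL}_2(K)$ that takes $\beta$ to $\infty$. Modulo a prime outside $S_F$, the forms $F$ and $C_2$ have no common root and $\beta$ is non-zero. So $E$ is semistable at such a prime, and the valuation of its minimal discriminant there is divisible by $l$.

As \eqref{TM} is insoluble, $z$ has a prime factor outside $S_F$. At that prime $j$ has valuation at most $-2l$. We now use three results.
\begin{itemize}
\item The non-modular elliptic curves over $K$ have only finitely many $j$-invariants \cite[Theorem 5]{FLS}. So $E$ is modular for large $l$.
\item Over a totally real Galois field, $\rhobar_{E,l}$ is irreducible if $E$ is semistable above $l$ and $l$ exceeds a constant depending on the field \cite[Theorem 2]{FSirr}. We apply this over the Galois closure of $K$.
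\item For large $l$, suppose that $E$ is modular, that $\rhobar_{E,l}$ is irreducible, and that $E$ is semistable above $l$ with discriminant valuations there divisible by $l$. Then $\rhobar_{E,l}$ arises from a Hilbert newform $\ff$ of parallel weight $2$ and trivial character. Its level is the conductor of $E$ with those multiplicative primes removed at which $l$ divides the valuation of the minimal discriminant \cite[Theorem 7]{FS}.
\end{itemize}
The level is supported on $S_F$ and has bounded exponents. So a single newform $\ff$ occurs for infinitely many $l$, and we keep only these $l$.

Fix $\fp\notin S_F$. Modulo a prime above $l$, the Hecke eigenvalue $a_\fp(\ff)$ is congruent to $a_\fp(E)$ or to $\pm(\N\fp+1)$, according as $E$ has good or multiplicative reduction at $\fp$. These integers lie in a finite set, so for large $l$ the congruence is an equality. Since $|a_\fp(\ff)|<\N\fp+1$, the reduction is good. Thus $a_\fp(\ff)$ is a rational integer, and it is odd exactly when $F$ has no root modulo $\fp$.

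It follows that $\ff$ has rational eigenvalues. By the Chebotarev and Brauer--Nesbitt theorems, its mod $2$ representation is the action of Galois on the roots of $F$, through $S_3\cong\GL_2(\F_2)$. As $\fq\parallel\Delta_F$, this representation is ramified at $\fq$.

We claim that the local component of $\ff$ at $\fq$ is in the discrete series. Suppose not. By local-global compatibility \cite{Ca,Ta,Bl}, the Galois representations of $\ff$ are then, locally at $\fq$, sums of two characters. Their restrictions to inertia are $\chi$ and $\chi^{-1}$, where $\chi$ has finite order and is independent of $l$. By \eqref{local} and \eqref{frey} there are two cases.

If $\beta$ reduces to the double root of $F$ modulo $\fq$, then $j$ is integral at $\fq$ and $\ord_\fq\Delta_E\equiv3\pmod6$. Inertia acts on $E[l]$ through a cyclic group of order $4$, whose generator has eigenvalues $\pm\sqrt{-1}$. Frobenius exchanges the two eigenlines, because $\N\fq\equiv3\pmod4$. So the local representation is absolutely irreducible, a contradiction.

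Otherwise $\ord_\fq j<0$. Then $\chi^2$ is trivial modulo a prime above $l$, and so $\chi^2=1$ once $l$ is large. Inertia at $\fq$ therefore acts by $\pm1$ in the $2$-adic representation of $\ff$, and trivially modulo $2$. This is again a contradiction, and the claim is proved.

A Hilbert newform of parallel weight $2$, with rational eigenvalues and a discrete series component at a finite prime, has the $L$-function and conductor of an elliptic curve over $K$ \cite[Theorem 8]{FS}. Let $E'$ be this curve. It has good reduction outside $S_F$, and its points of order $2$ are in Galois-equivariant bijection with the roots of $F$. The M\"obius transformation taking their abscissae to these roots is therefore defined over $K$. Let $\beta'$ be the image of $\infty$. Then $j(E')$ is given by \eqref{frey} with $\beta'$ in place of $\beta$.

Scale $\beta'$ to a pair of integers of $K$ whose gcd is supported on $S$. Since $j(E')$ is integral outside $S_F$, no prime outside $S_F$ divides $F(\beta')$. So $\beta'$ solves \eqref{TM}, a contradiction.
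\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $F$ be irreducible and satisfy the conclusions of Theorems \ref{thmTM} and \ref{thmreal}. The exponent $l\geq4$ of a solution is divisible by $4$, $6$, $9$ or a prime between $5$ and $A_F$. For each of these finitely many exponents, the theorem of Darmon and Granville \cite{DG} leaves finitely many points $(x:y)$. Each point determines the ideal $F(x,y)\cO_K$. This ideal is non-zero, and it is proper by Theorem \ref{thmTM}. So it is an $l$-th power for only finitely many $l$.
\end{proof}

\end{document}
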